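\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Hil}{\operatorname{Hil}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\ip}{\mathrm{int}}
\newcommand{\fp}{\mathrm{fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Asymptotic dimension]{The asymptotic dimension of the Hilbert geometry
and of mapping class groups}
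\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hilbert geometry on any bounded convex domain of $\R^n$ has
asymptotic dimension $n$. The proof pushes cocycles across the level sets of a
horofunction, and it applies to many other spaces. For a group that is virtually
of type $FP$ and has finite asymptotic dimension, we prove that this dimension
exceeds the virtual cohomological dimension by at most one, and that the two are
equal if the group is CAT(0), coarsely injective, or a Poincar\'e duality group.
In particular, the mapping class group of a closed surface of genus $g\ge2$ has
asymptotic dimension $4g-5$.
\end{abstract}

\maketitle

\section{Introduction}

Asymptotic dimension is the large-scale counterpart of covering dimension. A
metric space $X$ satisfies $\asdim X\le m$ if, for each $r>0$, it can be covered
by sets of uniformly bounded diameter in such a way that no ball of radius $r$
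meets more than $m+1$ of them. The least such $m$, or $\infty$ if there is none,
does not increase on passing to a subset and is unchanged by quasi-isometries.
It is therefore defined for finitely generated groups. A survey may be found
in~\cite{BD}.

The notion was introduced by Gromov~\cite{Gromov}. It became prominent when
Yu~\cite{Yu} proved the Novikov conjecture for groups having a finite
classifying space and finite asymptotic dimension.

Finiteness has been established for many spaces, but the exact value is known
much less often. Carlsson and Goldfarb~\cite{CG} showed that a symmetric space
of non-compact type has asymptotic dimension equal to its dimension. Buyalo and
Lebedeva~\cite{BL} found the value for hyperbolic groups, where it is one more
than the dimension of the boundary. For Coxeter groups, finiteness was proved
in~\cite{DJ}, and in the right-angled case the dimension of the Davis complex is
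an upper bound~\cite{Dr08}. For mapping class groups, Bell and
Fujiwara~\cite{BF} computed the value in genus at most two. Bestvina, Bromberg,
and Fujiwara~\cite{BBF} proved finiteness in general and asked for more precise
information. The best general upper bound that we know of, due to Behrstock,
Hagen, and Sisto~\cite{BHS}, is quadratic in the complexity of the surface.

For groups there is a natural candidate for the answer. Recall that a group is
of type $FP$ if $\Z$ has a resolution of finite length by finitely generated
projective modules over its group ring. If $G$ has a subgroup of finite index of
this type, then its virtual cohomological dimension satisfies
$\vcd G\le\asdim G$; see~\cite{Dr09}. Examples of Sapir~\cite{Sapir} show that
the right-hand side may be infinite. Whether equality holds when it is finite
has been an open problem.

We approach these questions through the Hilbert geometry. Let $\Omega$ be a
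bounded open convex subset of $\R^n$, with $n\ge1$, viewed as a cross section of
an open convex cone $C\subset\R^{n+1}$. Write $x\le y$ when $y-x$ is in the
closure of $C$, and let $M(y/x):=\inf\{\lambda>0\mid y\le\lambda x\}$ for
$x\in C$. The Hilbert distance
\begin{equation}
\label{eq:split}
\Hil(x,y):=\log M(x/y)+\log M(y/x)
\end{equation}
is the sum of the Funk distance and its reverse. It depends only on the rays
through $x$ and $y$, and is a proper metric on $\Omega$ for which segments are
geodesics and balls are convex. Mineyama and Oguni~\cite{MO} studied its coarse
geometry and proved that the asymptotic dimension is $2$ when $n=2$. To our
knowledge, the value in higher dimension was not known.

Walsh~\cite{Walsh} determines the horofunction
boundary of this metric. He treats the two terms of~\eqref{eq:split} separately,
and finds that each horofunction is the sum of a reverse Funk horofunction,
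attached to a point $\xi\in\partial C$, and a Funk horofunction, governed by the
tangent cone at $\xi$. The simplest such sums are
\begin{equation}
\label{eq:horo}
h(x):=\log M(\xi/x)+\log\phi(x),
\end{equation}
where $\phi$ is a linear functional that is positive on $C$ and vanishes at
$\xi$. If $\phi$ spans an extreme ray of the dual cone, then $h$ is, up to a
constant, one of the Busemann points of~\cite[Theorem~1.1]{Walsh}. The linear
maps $x\mapsto x+e^{-t}\phi(x)\xi$ leave the second summand unchanged and act on
the first by an explicit formula. As a result, they collapse $\Omega$ onto the
horoballs of $h$ without increasing distances. We call a structure of this kind
a \emph{sweep}. We use it to gather a cocycle onto widely spaced horospheres,
remove its integer part there, and spread the remainder thinly.

Here are our results.

\begin{theorem}
\label{thm:hilbert}
The Hilbert geometry on any bounded open convex subset of $\R^n$ has asymptotic
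dimension $n$.
\end{theorem}

Sweeps also exist in other spaces. Say that a metric space $E$ has a
\emph{bounded bicombing} if there are a constant $L$ and, for all $b,x\in E$, a
constant-speed geodesic $\gamma_{b,x}:[0,1]\to E$ from $b$ to $x$, such that
\[
d(\gamma_{b,x}(\theta),\gamma_{b,y}(\theta))\le L\,(d(x,y)+1)
\qquad\text{for all $b$, $x$, $y$, and $\theta$.}
\]
This holds in CAT(0) spaces, and in injective metric spaces by~\cite{Lang}.

\begin{theorem}
\label{thm:groups}
Let $G$ be a group that is virtually of type $FP$ and has finite asymptotic
dimension. Then
\[
\vcd G\le\asdim G\le\vcd G+1.
\]
Moreover, $\asdim G=\vcd G$ in each of the following cases:
\begin{itemize}
\item[(i)] $G$ is quasi-isometric to a space with a bounded bicombing;
\item[(ii)] $G$ is quasi-isometric to a closed convex subset of a Hilbert
geometry;
\item[(iii)] $G$ is virtually a Poincar\'e duality group.
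\end{itemize}
\end{theorem}

This gives the exact value for all Coxeter groups, and shows that the
fundamental group of a closed aspherical $n$-manifold has asymptotic dimension
either $n$ or $\infty$; see section~\ref{sec:examples}. Our last theorem answers
the question about mapping class groups.

\begin{theorem}
\label{thm:mcg}
Let $\Sigma$ be an orientable surface of genus $g$ with $p$ punctures, where
$2g-2+p>0$. Then
\[
\asdim\Mod(\Sigma)=
\begin{cases}
p-3,&\text{if $g=0$},\\
4g-5,&\text{if $p=0$},\\
4g-4+p,&\text{otherwise}.
\end{cases}
\]
\end{theorem}

Several ideas in the proofs come from elsewhere. Dranishnikov~\cite{Dr09},
following Alexandroff's theorem for compacta, showed that a finite asymptotic
dimension is detected by bounded integral cocycles; Lemma~\ref{lem:lower} is a
version of this step. The probability measures of Lemma~\ref{lem:measures} are
the usual witnesses that finite asymptotic dimension implies
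property~A~\cite{HR}. Rounding real cochains to integral ones, and using a
combing to bound cochains, go back at least to Gersten~\cite{Gersten}.
Definition~\ref{def:hd} is close to the coarse cohomological dimension of
Margolis~\cite{Margolis}. The steps we believe to be new are
Proposition~\ref{pro:round} and Lemmas~\ref{lem:primitive} and~\ref{lem:pd}.

\section{Cocycles on a space with a sweep}

Let $(X,d)$ be a metric space, on which we fix a total order. We write $B(Y,r)$
for the closed $r$-neighbourhood of a point or subset $Y$.

Let $S_*$ be the complex of oriented integral chains on $X$. Thus $S_k$ is
generated by the simplices $[x_0,\dots,x_k]$ with $x_i\in X$, which change sign
under a transposition and vanish if two entries agree. The subcomplex generated
by the simplices of diameter at most $R$ is denoted by $S^R_*$. The norm of a
chain is the sum of the absolute values of its coefficients.

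A \emph{$k$-cochain at scale $R$} is a homomorphism $z:S^R_k\to\R$, which we
extend linearly to real chains. It restricts to every smaller scale. Its
coboundary is $\delta z:=z\partial$, its norm $\|z\|$ is the supremum of $|z|$
over simplices, and $\supp z\subset X$ is the set of vertices of the simplices on
which it is non-zero. Rounding its values on simplices towards zero gives a
decomposition
\[
z=z^{\ip}+z^{\fp},
\]
where $z^{\ip}$ is integral, $\|z^{\fp}\|\le1$, and both are supported in
$\supp z$.

A homomorphism $T:S_k^R\to S_l$ has \emph{bound} $K$ if, for each simplex
$\sigma$, the norm of $T\sigma$ is at most $K$ and each vertex of $T\sigma$ is
within $K$ of each vertex of $\sigma$. In this case $zT$ is defined for every
$l$-cochain $z$ at scale $2K$, and
\[
\|zT\|\le K\|z\|\qquad\text{and}\qquad\supp(zT)\subset B(\supp z,K).
\]
A graded map is \emph{controlled} if it has a bound in each degree.

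\begin{definition}
\label{def:hd}
We write $\hd X\le n$ if, for every $R$, there is a controlled
augmentation-preserving chain map $P:S^R_*\to S_*$ that vanishes in all degrees
greater than $n$.
\end{definition}

This condition is invariant under quasi-isometries, since one may compose $P$
with the chain maps induced by a quasi-isometry and a quasi-inverse.

\begin{lemma}
\label{lem:reduction}
Suppose that $\hd X\le n$, and let $R>0$ and $m\ge n$. Then there are a number
$K\ge R$ and maps $P$ and $H$ from $S^R_*$ to $S_*$, of degrees $0$ and $1$,
having bound $K$ in degrees at most $m$, such that:
\begin{itemize}
\item[(a)] if $z$ is a $k$-cocycle at scale $2K$, with $k\le m$, then
$z=zP+\delta(zH)$ at scale $R$, and $zP=0$ if $k>n$;
\item[(b)] if $w$ is any $n$-cochain at scale $2K$, then $wP$ is a cocycle at
scale $R$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $P$ as in Definition~\ref{def:hd}. Let $H\sigma$ be the cone, from the least
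vertex of $\sigma$, over the chain $\sigma-P\sigma-H\partial\sigma$. By induction
on the degree, this chain is a reduced cycle, $H$ is controlled, and
$1-P=\partial H+H\partial$. This gives~(a). Statement~(b) holds because
$P\partial=\partial P=0$ in degree $n+1$.
\end{proof}

We call $(P,H,K)$ a \emph{reduction at scale $R$}.

We will also need the prism operator. Let $f$ and $g$ assign to each point of $X$
a finitely supported probability measure on $X$, for instance a single point.
Expanding multilinearly, we get a chain map
$f_\#[x_0,\dots,x_k]:=[f(x_0),\dots,f(x_k)]$ into the real chains. For
$x_0<\dots<x_k$, let
\[
\Theta[x_0,\dots,x_k]:=\sum_{i=0}^k(-1)^i[f(x_0),\dots,f(x_i),g(x_i),\dots,g(x_k)].
\]
Then $g_\#-f_\#=\partial\Theta+\Theta\partial$. For a $k$-simplex $\sigma$, the
norm of $\Theta\sigma$ is at most $k+1$, and $\Theta\sigma=0$ if $f$ and $g$
agree on the vertices of $\sigma$.

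\begin{definition}
A \emph{sweep} of $X$ consists of a $1$-Lipschitz function $h:X\to\R$, called the
height, and maps $\pi_t:X\to X$, for $t\in\Z$, such that, for some $L\ge1$ and all
$x$, $y$, $s$, and $t$,
\begin{align}
|h(\pi_tx)-\min(h(x),t)|&\le L,\label{eq:s1}\\
d(x,\pi_tx)&\le\max(h(x)-t,0)+L,\label{eq:s2}\\
d(\pi_sx,\pi_ty)&\le L\,(d(x,y)+|s-t|+1).\label{eq:s3}
\end{align}
\end{definition}

Redefining $\pi_tx$ to be $x$ whenever $h(x)\le t$ moves it by at most $L$, and
so gives a sweep with constant $3L$. In the rest of this section we assume that
this has been done. The height $h(\sigma)$ of a simplex is the greatest height of
its vertices.

\begin{lemma}
\label{lem:shadow}
Suppose that $X$ has a sweep, and let $n\ge1$ and $R>0$. There are constants
$R^+\ge R$ and $A$ with the following property. If $z$ is an $n$-cocycle at scale
$R^+$ and $h(\supp z)\subset[a,a+\ell]$, then $z=\delta u$ at scale $R$, where
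$\|u\|\le n(\ell+A)\|z\|$ and
\begin{equation}
\label{eq:shadow}
d(x,\supp z)\le h(x)-a+A\qquad\text{for all $x\in\supp u$.}
\end{equation}
\end{lemma}
\begin{proof}
Set $R^+:=L(R+2)$, $\beta:=L+R^+$, and $A:=2\beta+2R+1$. Let $\Theta_t$ be the
prism operator from $\pi_t$ to $\pi_{t+1}$, and let $\sigma$ be a simplex of
diameter at most $R$. By~\eqref{eq:s3}, the set
$\pi_t\sigma\cup\pi_{t+1}\sigma$ has diameter at most $R^+$.

If $\Theta_t\sigma\ne0$, then some vertex $y$ of $\sigma$ has $h(y)>t$. So,
by~\eqref{eq:s1}, all vertices of $\Theta_t\sigma$ have height within $\beta$ of
$t$. It follows that $z\Theta_t=0$ unless $a-\beta\le t\le a+\ell+\beta$. Thus
$u:=\sum_tz\Theta_t$ is a sum of at most $\ell+A$ terms, each of norm at most
$n\|z\|$.

Since $z$ is a cocycle, $\delta(z\Theta_t)=z(\pi_{t+1})_\#-z(\pi_t)_\#$. For an
$n$-simplex $\sigma$, the number $z((\pi_t)_\#\sigma)$ equals $z(\sigma)$ when $t$
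is large, and zero when $-t$ is large. Summing over $t$ gives $\delta u=z$.

Finally, suppose that $z(\Theta_t\sigma)\ne0$, let $y$ be as above, and let $x$ be
any vertex of $\sigma$. Then $\pi_ty$ is within $R^+$ of $\supp z$. Hence,
by~\eqref{eq:s2},
\[
d(x,\supp z)\le R+(h(y)-t+L)+R^+\le h(x)-a+2R+2\beta.\qedhere
\]
\end{proof}

\begin{definition}
We say that $X$ admits \emph{rounding in degree $k\ge1$} if for every $R$ there
is $D\ge R$ such that each $k$-cocycle $z$ at scale $D$ with bounded support can
be written, at scale $R$, as
\[
z=z'+\delta u+z''.
\]
Here $z'$ is required to be an integral cocycle, $\|z''\|\le1$, and each of $z'$,
$u$, and $z''$ is supported in $B(\supp z,D)$.
\end{definition}

Observe that nothing is assumed about the norm of $z$. If $\hd X\le n$, then
Lemma~\ref{lem:reduction}(a) gives rounding in every degree greater than $n$,
with $z'=z''=0$. The sweep is needed for degree $n$.

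\begin{proposition}
\label{pro:round}
If $X$ has a sweep and $\hd X\le n$, with $n\ge1$, then $X$ admits rounding in
degree $n$.
\end{proposition}
\begin{proof}
Fix $R$. In the notation of Lemma~\ref{lem:shadow}, choose a reduction $(P,H,K)$
at scale $R^+$, and then a reduction $(P',H',K')$ at scale $(2K)^+$. Let
$N\ge3K'$ be a number to be specified later; note that $K'\ge K\ge R$. Let $z$ be
an $n$-cocycle at scale $2K'$ with bounded support.

We first cut $z$ into bands. For $j\in\Z$, let $w_j$ agree with $z$ on the
simplices with height in $[jN,(j+1)N)$ and vanish on the others. Only finitely
many $w_j$ are non-zero. By Lemma~\ref{lem:reduction}, each $z_j:=w_jP'$ is a
cocycle at scale $(2K)^+$, and at that scale
\begin{equation}
\label{eq:r1}
z=\sum_jz_j+\delta(zH').
\end{equation}
The heights on $\supp z_j$ lie in $[(j-1)N,(j+2)N]$.

Next we gather each band near a single level. Lemma~\ref{lem:shadow} gives $u_j$
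with $\delta u_j=z_j$ at scale $2K$. Let $\bar u_j$ agree with $u_j$ on simplices
of height at most $(j+3)N$ and vanish on the others, and define
\begin{equation}
\label{eq:r2}
y_j:=z_j-\delta\bar u_j.
\end{equation}
This is a cocycle at scale $2K$. It vanishes on a simplex if all the vertices
have height at most $(j+3)N$, and also if they all have height greater than this.
So the heights on $\supp y_j$ are within $2K$ of $(j+3)N$.

Now we remove the integer part. At scale $R^+$,
\begin{equation}
\label{eq:r3}
y_j=y_j^{\ip}P+v_j+\delta(y_jH),\qquad\text{where $v_j:=y_j^{\fp}P$.}
\end{equation}
By Lemma~\ref{lem:reduction}(b), both $y_j^{\ip}P$ and $v_j$ are cocycles. The
first is integral. The second has norm at most $K$, and the heights on its
support are within $3K$ of $(j+3)N$. So Lemma~\ref{lem:shadow} gives $u_j'$ with
$\delta u'_j=v_j$ at scale $R$ and $\|u_j'\|\le\Lambda$, where $\Lambda$ depends
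on neither $N$, $j$, nor $z$.

Lastly we spread $v_j$. Let $\chi_j:\R\to[0,1]$ be equal to $1$ up to $(j+4)N$,
equal to $0$ from $(j+5)N$ on, and affine in between. Define
\begin{equation}
\label{eq:r4}
\tilde u_j(\tau):=\chi_j(h(\tau))\,u_j'(\tau)
\qquad\text{and}\qquad
z''_j:=v_j-\delta\tilde u_j.
\end{equation}
Let $\sigma$ be an $n$-simplex of diameter at most $R$, with facets $\sigma_i$.
Since $v_j(\sigma)=\chi_j(h(\sigma))v_j(\sigma)$, we have
\[
z''_j(\sigma)=\sum_{i=0}^n(-1)^i
\big(\chi_j(h(\sigma))-\chi_j(h(\sigma_i))\big)\,u'_j(\sigma_i).
\]
This has absolute value at most $(n+1)\Lambda R/N$. It vanishes unless
$(j+4)N<h(\sigma)<(j+5)N+R$, which happens for at most two values of $j$. We
choose $N\ge2(n+1)\Lambda R$, so that $z'':=\sum_jz''_j$ has norm at most $1$.

Combining \eqref{eq:r1}--\eqref{eq:r4} gives the required decomposition, with
$z':=\sum_jy_j^{\ip}P$. It remains to check the supports.
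By~\eqref{eq:shadow}, and because of the cut-offs, $\supp\bar u_j$ is within
$4N$ plus a constant of $\supp z_j$, and $\supp\tilde u_j$ is within $2N$ plus a
constant of $\supp v_j$. Every other operation enlarges supports by at most $K'$.
So all the terms are supported within a distance of $\supp z$ that does not
depend on $z$.
\end{proof}

\section{Dimension of a metric space}

We now turn information about cocycles into covers. Shrinking a cover does not
increase the number of members meeting a ball, so we may use partitions in the
definition of asymptotic dimension.

\begin{lemma}
\label{lem:measures}
Let $\{U_v\}$ be a partition of $X$ into non-empty sets of diameter at most $E$,
such that each ball of radius $2\rho$ meets at most $m+1$ of them. Choose points
$x_v\in U_v$. Then there are probability measures $\mu(x)$, for $x\in X$,
supported on $\{x_v\mid d(x,U_v)<\rho\}$, such that
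\[
\|\mu(x)-\mu(y)\|_1\le4(m+1)\,d(x,y)/\rho.
\]
In particular, $\mu(x)$ is supported in $B(x,\rho+E)$.
\end{lemma}
\begin{proof}
Let $a(x)$ give mass $\max(\rho-d(x,U_v),0)$ to $x_v$, and let
$\mu(x):=a(x)/\|a(x)\|_1$. We have $\|a(x)\|_1\ge\rho$ and
$\|a(x)-a(y)\|_1\le2(m+1)d(x,y)$. Now use the inequality
$\|\mu(x)-\mu(y)\|_1\le2\|a(x)-a(y)\|_1/\|a(x)\|_1$.
\end{proof}

The point of the next lemma is that the bound on $b$ does not depend on $R$.

\begin{lemma}
\label{lem:primitive}
Let $m\ge2$. Suppose that $\asdim X\le m$, that $\hd X\le m-1$, and that $X$
admits rounding in degree $m-1$. Then for every $R$ there is $D\ge R$ with the
following property. If $c$ is an integral $m$-cocycle at scale $D$ with bounded
support and $\|c\|\le1$, then $c=\delta b$ at scale $R$, where $b$ is integral,
$\|b\|\le2m+2$, and $\supp b\subset B(\supp c,D)$.
\end{lemma}
\begin{proof}
Let $D_0$ be the constant associated to $R$ by the rounding property, and let
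$(P,H,K)$ be a reduction at scale $D_0$, valid up to degree $m$. By
Lemma~\ref{lem:measures}, there are $T>0$ and probability measures $\mu(x)$,
finitely supported in $B(x,T)$, such that $\|\mu(x)-\mu(y)\|_1\le1/K$ whenever
$d(x,y)\le2K$. Take $D\ge2K+2T$, and let $c$ be as in the statement.

Since chains are alternating,
\[
\mu_\#[x_0,\dots,x_m]=[\mu(x_0),\,\mu(x_1)-\mu(x_0),\,\mu(x_2),\dots,\mu(x_m)].
\]
So $\tilde c:=c\mu_\#$ is a cocycle at scale $2K$ of norm at most $1/K$. If
$\Theta$ is the prism operator from $\mu$ to the identity, then
$c=\tilde c+\delta(c\Theta)$ at scale $2K$, and $\|c\Theta\|\le m$.

By Lemma~\ref{lem:reduction}(a), the cochains
\[
b_1:=cH\qquad\text{and}\qquad b_2:=c\Theta+\tilde cH
\]
both have coboundary $c$ at scale $D_0$. The first is integral, and the second
has norm at most $m+1$. Their difference is an $(m-1)$-cocycle with bounded
support, so rounding gives $b_1-b_2=z'+\delta u+z''$ at scale $R$. Define
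\[
b:=b_1-z'-\delta(u^{\ip})=b_2+z''+\delta(u^{\fp}).
\]
The first expression shows that $b$ is integral and that $\delta b=c$. The second
shows that $\|b\|\le(m+1)+1+m$. All the cochains used are supported within a
distance of $\supp c$ that does not depend on $c$, and we increase $D$ to exceed
this distance.
\end{proof}

\begin{lemma}
\label{lem:lower}
Under the hypotheses of Lemma~\ref{lem:primitive}, $\asdim X\le m-1$.
\end{lemma}
\begin{proof}
We begin by fixing finitely many model maps, which depend only on $m$. Let
$\Delta^k$ be the standard simplex with the $\ell^1$ metric, and write $\alpha_*$
for the simplicial map induced by a map $\alpha$ of vertices.

For each $\alpha:\{0,\dots,m-1\}\to\{0,\dots,m\}$ and each integer $j$ with
$|j|\le2m+2$, choose a continuous map
$F_{\alpha,j}:\Delta^{m-1}\to\partial\Delta^m$ that agrees with $\alpha_*$ on the
boundary and is such that the singular cycle $F_{\alpha,j}-\alpha_*$ has degree
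$j$. This is possible because $m\ge2$. We take $F_{\alpha,0}=\alpha_*$.

Let $\beta$ be a self-map of $\{0,\dots,m\}$, let $\beta_i$ be its restriction to
the $i$th facet, and let $\mathbf j=(j_0,\dots,j_m)$ be a list of integers in the
same range. The maps $F_{\beta_i,j_i}$ fit together to give a self-map of
$\partial\Delta^m$ of degree
\[
\sgn\beta+\sum_i(-1)^ij_i,
\]
where $\sgn\beta=0$ if $\beta$ is not a bijection. Whenever this degree is zero,
we use Hopf's theorem to choose a continuous extension
$F_{\beta,\mathbf j}:\Delta^m\to\partial\Delta^m$. There is $\eta\in(0,1/m)$ such
that each of the maps $F_{\alpha,j}$ and $F_{\beta,\mathbf j}$ sends points at
distance at most $\eta$ to points at distance less than $1/m$.

Now fix $r>0$. Let $\rho:=4(m+1)r/\eta$, and take $\{U_v\}$, $E$, and $\mu$ as in
Lemma~\ref{lem:measures}. Let $\mathcal N$ be the simplicial complex on the
points $x_v$ in which a set of vertices spans a simplex when the corresponding
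sets $U_v$ all meet a single ball of radius $2\rho$. It has dimension at most
$m$, and the vertex set of each simplex has diameter at most $R:=4\rho+2E$. We
view $\mu$ as a map from $X$ to $\mathcal N$. If $d(x,y)\le r$, then $\mu(x)$ and
$\mu(y)$ lie in a common simplex and are at distance at most $\eta$.

Let $D$ be given by Lemma~\ref{lem:primitive} for this $R$. Choose a second
uniformly bounded partition $\{W_i\}_{i\in I}$, such that each ball of radius
$10D$ meets at most $m+1$ of its members. For $x\in W_i$, call $q(x):=i$ the
\emph{colour} of $x$. For each set $J$ of $m+1$ colours, fix an identification of
$J$ with $\{0,\dots,m\}$. Define an $m$-cochain $c_J$ at scale $D$ by letting
$c_J[x_0,\dots,x_m]$ be the sign of $(q(x_0),\dots,q(x_m))$ if this is a
permutation of $J$, and zero otherwise. It is a coc ycle, because $q_\#$
annihilates every $(m+1)$-simplex of diameter at most $D$. Its support $Y_J$ is
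bounded. Let $b_J$ be the cochain given by Lemma~\ref{lem:primitive} for $c_J$.

Each point of $Y_J$ is within $D$ of every $W_i$ with $i\in J$. Hence all points
within $9D$ of $Y_J$ have their colour in $J$, and no point of $Y_{J'}$ with
$J'\ne J$ is within $9D$ of $Y_J$. Say that a simplex of $\mathcal N$ has
\emph{type $J$} if one of its vertices is in $B(Y_J,D)$. A simplex has at most
one type, and if it has type $J$, then all its colours are in $J$. A simplex with
no type has at most $m$ colours, and every $b_J$ vanishes on it.

We define a map $\Phi$ from $\mathcal N$ to the probability measures on $I$,
identifying each simplex with a standard one by means of the order on $X$. On
simplices that have no type, or have dimension at most $m-2$, let $\Phi:=q_*$. On
an $(m-1)$-simplex $\tau$ of type $J$, let $\Phi:=F_{q|_\tau,-b_J(\tau)}$. On an
$m$-simplex $\sigma$ of type $J$, let $\Phi:=F_{q|_\sigma,\mathbf j}$ with
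$j_i:=-b_J(\sigma_i)$; the relevant degree is
$c_J(\sigma)-\delta b_J(\sigma)=0$. These definitions agree on common faces.

The map $\nu:=\Phi\circ\mu$ has the following three properties. Each $\nu(x)$ has
at most $m$ non-zero coordinates. If $d(x,y)\le r$, then
$\|\nu(x)-\nu(y)\|_1<1/m$. If $\nu(x)_i>0$, then $d(x,W_i)\le R+2D$, because
either $i$ is the colour of a point in the support of $\mu(x)$, or the simplex
spanned by this support has a type containing $i$.

Let $V_i:=\{x\in X\mid\nu(x)_i\ge1/m\}$. These sets cover $X$ by the first
property, and are uniformly bounded by the third. If $B(x,r)$ meets $V_i$, then
$\nu(x)_i>0$ by the second. So $B(x,r)$ meets at most $m$ of them.
\end{proof}

\begin{proposition}
\label{pro:general}
Let $X$ have finite asymptotic dimension and satisfy $\hd X\le n$, with $n\ge1$.
Then $\asdim X\le n+1$. If $X$ admits rounding in degree $n$, in particular if it
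has a sweep, then $\asdim X\le n$.
\end{proposition}
\begin{proof}
Let $m:=\asdim X$. If $m\ge n+2$, then $X$ admits rounding in degree $m-1$, and
Lemma~\ref{lem:lower} gives a contradiction. The same is true for $m=n+1$ when
$X$ admits rounding in degree $n$. The assertion about sweeps follows from
Proposition~\ref{pro:round}.
\end{proof}

\section{Dimension of the Hilbert geometry}

We verify the three hypotheses of Proposition~\ref{pro:general} in turn. In this
section $d=\Hil$, and we identify $\Omega$ with the set of rays of $C$.

\begin{lemma}
\label{lem:hilsweep}
Every closed convex subset $X$ of $\Omega$ that is unbounded in the Hilbert
metric has a sweep.
\end{lemma}
\begin{proof}
Choose $\xi\in\partial\Omega$ in the Euclidean closure of $X$, and a linear
functional $\phi$ that is positive on $C$ and vanishes at $\xi$. Define $h$
by~\eqref{eq:horo}. It is constant on rays. It is $1$-Lipschitz, because
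$M(\xi/x)\le M(\xi/y)M(y/x)$ and $\phi(x)\le M(x/y)\phi(y)$. Let
\[
\pi_tx:=x+e^{-t}\phi(x)\xi.
\]
The ray through this point meets the segment $[x,\xi)$, so $\pi_t$ preserves $X$.

The Funk part of $h$ is invariant, since $\phi(\pi_tx)=\phi(x)$. For the reverse
Funk part, we have $1/M(\xi/x)=\sup\{\lambda\mid\lambda\xi\le x\}$, and adding
$s\xi$ to $x$ increases this quantity by $s$. Therefore
\[
e^{-h(\pi_tx)}=e^{-h(x)}+e^{-t},
\]
which gives~\eqref{eq:s1} with $L=1$. From
$x\le\pi_tx\le(1+e^{h(x)-t})x$ we get~\eqref{eq:s2}. Finally, $\pi_s$ is linear
and order preserving, so it increases neither term of~\eqref{eq:split}. Also,
$\pi_ty\le\pi_sy\le e^{t-s}\pi_ty$ when $s\le t$. These two facts
give~\eqref{eq:s3}.
\end{proof}

The next lemma again treats the two halves of the metric separately. Comparisons
between the Hilbert distance and singular values are familiar for projective
automorphisms; see~\cite{DGK}.

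\begin{lemma}
\label{lem:hilfinite}
The asymptotic dimension of $\Omega$ is finite.
\end{lemma}
\begin{proof}
For $x\in\Omega$, the order interval $I_x:=\{v\mid-x\le v\le x\}$ is a symmetric
convex body in $\R^{n+1}$, and
$M(x/y)=\inf\{\lambda>0\mid I_x\subset\lambda I_y\}$. By John's theorem, there is
a positive definite matrix $g_x$ such that the image $E_x$ under $g_x$ of the
Euclidean unit ball satisfies $E_x\subset I_x\subset\sqrt{n+1}\,E_x$. So the Funk
distance $\log M(x/y)$ is within $\frac12\log(n+1)$ of $\log\|g_y^{-1}g_x\|$.
Adding the corresponding estimate for the reverse Funk distance gives
\[
\big|\Hil(x,y)-\log\big(\|g_y^{-1}g_x\|\,\|g_x^{-1}g_y\|\big)\big|\le\log(n+1).
\]
The logarithm on the left is unchanged when we rescale the matrices to have
determinant one. It is then within a constant factor of the Riemannian distance
between their cosets in $\mathrm{SL}_{n+1}(\R)/\mathrm{SO}(n+1)$. Thus $\Omega$
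embeds quasi-isometrically in this symmetric space, which has finite asymptotic
dimension by~\cite{CG}.
\end{proof}

Let $\|\cdot\|_x$ be the norm with unit ball $I_x$. For $x$ and $y$ in $\Omega$,
both $M(x/y)$ and $M(y/x)$ are at least $1$. So $d(x,y)\le R$ implies that
$e^{-R}\|\cdot\|_x\le\|\cdot\|_y\le e^R\|\cdot\|_x$. The Hilbert distance is the
length of the straight segment for the Finsler norm $M(v/y)+M(-v/y)$, which lies
between $\|v\|_y$ and $2\|v\|_y$. Since balls are convex, we conclude that
\begin{equation}
\label{eq:local}
e^{-R}\|y-y'\|_x\le d(y,y')\le2e^R\|y-y'\|_x
\qquad\text{for all $y,y'\in B(x,R)$.}
\end{equation}

\begin{lemma}
\label{lem:small}
There are $s>0$ and a uniformly bounded partition of $\Omega$ such that each set
of diameter less than $s$ meets at most $n+1$ of its members.
\end{lemma}
\begin{proof}
Call a family \emph{$s$-separated} if distinct members are at distance at least
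$s$. It suffices to cover $\Omega$ by $n+1$ uniformly bounded $s$-separated
families. We follow the usual proof of the finite union theorem~\cite{BD}.

Take a maximal $1$-separated set of points in $\Omega$. By~\eqref{eq:local} and a
volume count, the number of them in a ball of radius $4$ about any one of them is
bounded by some $p$. So they can be divided into $p$ classes, in each of which
all distances exceed $4$. Let $X_k$ be the union of the unit balls about the
points of the $k$th class. The sets $X_k$ cover $\Omega$. The balls making up
$X_k$ are $2$-separated and, by~\eqref{eq:local} and John's theorem, uniformly
bi-Lipschitz to subsets of $\R^n$. Hence, for each $\epsilon>0$, there is $s'>0$
such that $X_k$ is covered by $n+1$ families that are $s'$-separated and have
members of diameter at most $\epsilon$.

Suppose that $X_1\cup\dots\cup X_{k-1}$ is covered by uniformly bounded
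$s$-separated families $\mathcal U_0,\dots,\mathcal U_n$. Cover $X_k$ by families
$\mathcal V_0,\dots,\mathcal V_n$ as above, with $\epsilon=s/4$ and $s'\le s/4$.
A member of $\mathcal V_l$ is at distance less than $s'$ from at most one member
of $\mathcal U_l$. Merge it with that member if there is one, and otherwise keep
it as a new member. The resulting $n+1$ families are uniformly bounded and
$s'$-separated, and cover $X_1\cup\dots\cup X_k$. The lemma follows by induction.
\end{proof}

\begin{lemma}
\label{lem:hilhd}
We have $\hd\Omega\le n$.
\end{lemma}
\begin{proof}
Let $q:\Omega\to\Omega$ send each member of the partition of
Lemma~\ref{lem:small} to one of its points. Let $\sd$ be the barycentric
subdivision operator on $S_*$, formed using affine barycentres. Fix $R$, and let
$\sigma$ be a simplex of dimension at most $n+1$ and diameter at most $R$, having
$x$ as a vertex. All the simplices of $\sd^j\sigma$ lie in $B(x,R)$, and each
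subdivision multiplies their $\|\cdot\|_x$-diameter by at most $(n+1)/(n+2)$.
By~\eqref{eq:local}, there is $j$, independent of $\sigma$, for which they all
have Hilbert diameter less than $s$. The chain map $q_\#\sd^j$ is then
controlled and vanishes on $S^R_{n+1}$. We take $P$ to be this map in degrees at
most $n$, and zero in higher degrees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Lemmas~\ref{lem:hilsweep}, \ref{lem:hilfinite}, and~\ref{lem:hilhd} and
Proposition~\ref{pro:general} give $\asdim\Omega\le n$.

The opposite inequality is standard. If $\asdim\Omega\le n-1$, apply
Lemma~\ref{lem:measures} with $m=n-1$, and let $f(x)$ be the affine barycentre of
$\mu(x)$. The map $f$ is continuous and, since balls are convex, the
straight-line homotopy from the identity to $f$ moves points a bounded Hilbert
distance. This homotopy is therefore proper, and so $f$ has degree one and is
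surjective. But its image lies in countably many simplices of dimension at most
$n-1$, which is a contradiction.
\end{proof}

\section{Dimension of a group}

Let $G$ be an infinite group of type $FP$ with a left-invariant word metric, and
let $n:=\cd G$. Take a resolution $Q_*$ of $\Z$ of length $n$ by finitely
generated projective $\Z G$-modules. Since $G$ is torsion-free, the complex $S_*$
on $X=G$ is a free resolution of $\Z$. So there are equivariant
augmentation-preserving chain maps $\varphi:S_*\to Q_*$ and $\psi:Q_*\to S_*$,
and $\varphi\psi$ is equivariantly chain homotopic to the identity. The image of
$\psi$ lies in $S_*^{R_0}$ for some $R_0$.

Let $Q_k^*$ be the module of homomorphisms $f:Q_k\to\Z$ such that, for each $a$,
we have $f(ga)=0$ for all but finitely many $g\in G$. The complex $Q^*$ computes
$H^*(G;\Z G)$, and $H^n(G;\Z G)\ne0$; see~\cite[Chapter~VIII]{Brown}. There are
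only finitely many orbits of simplices of each degree and bounded diameter. Hence
$f\varphi$ has finite support at every scale whenever $f\in Q_k^*$. Conversely, if
$w$ is an integral $k$-cochain at scale $R_0$ with finite support, then
$w\psi\in Q_k^*$.

The second inequality in the next lemma is the known one mentioned in the
introduction.

\begin{lemma}
\label{lem:cd}
We have $\hd G\le n\le\asdim G$.
\end{lemma}
\begin{proof}
The map $\psi\varphi$ vanishes above degree $n$. It is controlled at each scale,
by equivariance and the finiteness of the number of orbits. So $\hd G\le n$.

Suppose that $\asdim G\le n-1$. Given $R$, take a uniformly bounded partition of
which each ball of radius $R$ meets at most $n$ members, and collapse each member
to one of its points. The induced chain map shows that $\hd G\le n-1$. So, by
Lemma~\ref{lem:reduction}(a), for every $f\in Q_n^*$ the cocycle $f\varphi$ is,
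at scale $R_0$, the coboundary of an integral cochain with finite support. Thus
$f\varphi\psi$, and hence $f$, is a coboundary in $Q^*$. This contradicts
$H^n(G;\Z G)\ne0$.
\end{proof}

\begin{lemma}
\label{lem:bicombing}
Let $E$ have a bounded bicombing. Let $X$ be an unbounded subset of $E$ whose
bounded subsets are finite, and suppose that $E=B(X,r)$ for some $r$. Then $X$
has a sweep whose height is a horofunction.
\end{lemma}
\begin{proof}
Take a sequence $(b_j)$ in $X$ leaving every bounded set, and let
$h_j:=d(b_j,\cdot)-d(b_j,b_0)$. For $x\in X$ and $t\in\Z$, and $j$ large enough,
let $p_j(x,t)$ be the point of $\gamma_{b_j,x}$ at which $h_j$ takes the value
$\min(h_j(x),t)$. Its distance from $x$ is $\max(h_j(x)-t,0)$.

Write $p:=p_j(x,s)=\gamma_{b_j,x}(\theta)$, $p':=p_j(y,t)$, and
$p'':=\gamma_{b_j,y}(\theta)$. Then $d(p,p'')\le L(d(x,y)+1)$, and
\[
d(p'',p')=|h_j(p'')-h_j(p')|\le d(p,p'')+d(x,y)+|s-t|.
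\]
Choose a point $\pi^j_tx$ of $X$ within $r+1$ of $p_j(x,t)$. The estimates above
show that $h_j$ and $\pi^j_t$ satisfy \eqref{eq:s1}--\eqref{eq:s3}, for large
$j$, with a constant independent of $j$. For fixed $x$ and $t$, the points
$\pi_t^jx$ lie in a finite set. We obtain the sweep by taking limits of $h_j$ and
$\pi^j_t$ along a non-principal ultrafilter.
\end{proof}

For Poincar\'e duality groups, we can round without a sweep.

\begin{lemma}
\label{lem:pd}
If $H^n(G;\Z G)\cong\Z$ as an abelian group, then $G$ admits rounding in
degree~$n$.
\end{lemma}
\begin{proof}
Let $f\in Q_n^*$ represent a generator, and let $\omega:=f\varphi$. This is an
integral cocycle with finite support at every scale. Fix $R$. In this proof, all
identities are at scale $R$ and the constants depend only on $G$ and $R$.

For each generator $a$ of $G$, the cocycle $a\omega$ differs from $\pm\omega$ by
the coboundary of a finitely supported cochain. Translating and summing along a
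path, we see that
\begin{equation}
\label{eq:move}
g'\omega=\pm g\omega+\delta u,
\qquad\text{with $\supp u\subset B(g,d(g,g')+K_1)$,}
\end{equation}
for all $g,g'\in G$.

Let $\tau$ be an $n$-simplex of diameter at most $R_0$, and let $\tau^*$ be its
dual cochain. Since $\tau^*\psi\in Q_n^*$, the cocycle $\tau^*\psi\varphi$ is an
integer multiple of $\omega$ plus the coboundary of a finitely supported cochain.
Every such $\tau$ is a translate of one of finitely many simplices having the
identity as a vertex. Apply Lemma~\ref{lem:reduction}(a) with $P=\psi\varphi$. We
find that each $n$-cocycle $z$ with finite support $Y$, at a sufficiently large
fixed scale, satisfies
\[
z=\sum_{g\in Y}t_g\,g\omega+\delta u,
\qquad\text{with $t_g\in\R$ and $\supp u\subset B(Y,K_2)$.}
\]

Let $N$ be a positive integer, and let $Y'$ be a maximal subset of $Y$ in which
all distances exceed $2N$. Using~\eqref{eq:move}, move each term of the sum to a
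point of $Y'$ at distance at most $2N$. The integer parts of the resulting
coefficients give an integral cocycle $z'$. Using~\eqref{eq:move} again, replace
each remaining term $t\,g\omega$, where $g\in Y'$ and $|t|\le1$, by the average of
the terms $\pm t\,g'\omega$ over $N$ distinct elements $g'$ of $B(g,N)$. These
balls are disjoint. So the result $z''$ is a combination of translates of
$\omega$ with coefficients at most $1/N$ in absolute value.

Since $\omega$ has finite support at scale $R$ and $G$ acts freely on simplices,
$\sum_{g}|g\omega(\sigma)|\le K_3$ for every $\sigma$ of diameter at most $R$.
Taking $N\ge K_3$ gives $\|z''\|\le1$. All the supports are within $2N$ plus a
constant of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
The result is trivial for finite groups. Passing to a subgroup of finite index,
we may assume that $G$ is infinite and of type $FP$, and in case~(iii) that it is
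a Poincar\'e duality group. The two inequalities follow from Lemma~\ref{lem:cd}
and Proposition~\ref{pro:general}.

In case~(i), let $X$ be the image of $G$ under the quasi-isometry, and in
case~(ii) let $X$ be the convex set. Then $X$ has a sweep, by
Lemma~\ref{lem:bicombing} or Lemma~\ref{lem:hilsweep}. By quasi-isometry
invariance, $\hd X\le\cd G$ and $\asdim X=\asdim G$. So
Proposition~\ref{pro:general} gives $\asdim G\le\cd G$. In case~(iii), the same
conclusion follows from that proposition and Lemma~\ref{lem:pd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mcg}]
Harer~\cite{Harer} proved that $\Mod(\Sigma)$ is a virtual duality group, hence
virtually of type $FP$, and that its virtual cohomological dimension is the
number in the statement. Its asymptotic dimension is finite by~\cite{BBF}.
Haettel, Hoda, and Petyt~\cite{HHP} proved that it is quasi-isometric to a
coarsely injective space, and that such a space is coarsely dense in its
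injective hull. So $\Mod(\Sigma)$ is quasi-isometric to an injective metric
space. Every injective space has a conical geodesic bicombing~\cite{Lang}, which
is a bounded bicombing with $L=1$. Thus Theorem~\ref{thm:groups}(i) applies.
\end{proof}

\section{Examples}
\label{sec:examples}

We record some further cases of Theorem~\ref{thm:groups}.

\begin{example}
A finitely generated Coxeter group $W$ is virtually torsion-free and acts
properly and cocompactly on its Davis complex, which is CAT(0)~\cite{Davis}. Its
asymptotic dimension is finite~\cite{DJ}. So $\asdim W=\vcd W$. The same holds
for every virtually torsion-free group acting properly and cocompactly on a
CAT(0) cube complex, since Wright~\cite{Wright} proved that finite-dimensional
CAT(0) cube complexes have finite asymptotic dimension.
\end{example}

\begin{example}
Let $G$ be a discrete group of projective automorphisms of $\Omega$ acting
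cocompactly on a non-empty closed convex subset $X$. By Selberg's lemma, $G$ has
a torsion-free subgroup of finite index. This subgroup acts freely and
cocompactly on the nerve of an invariant locally finite cover of $X$ by open
balls of equal radius, and the nerve is contractible because balls are convex. So
$G$ is virtually of type $FP$. Its asymptotic dimension is finite by
Lemma~\ref{lem:hilfinite}, and hence equals $\vcd G$.
\end{example}

\begin{example}
The fundamental group of a closed aspherical $n$-manifold is a Poincar\'e duality
group of dimension $n$. Its asymptotic dimension is therefore either $n$ or
infinite. The second alternative occurs already for $n=4$, by~\cite{Sapir}.
\end{example}

We do not know whether the value $\vcd G+1$ in Theorem~\ref{thm:groups} is
attained by any group. Also, our covers come with no linear bound on their
diameters, so we make no claim about the Assouad--Nagata dimension.

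\end{document}
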